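\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ind}{\mathbin{\perp\!\!\!\perp}}
\newcommand{\wk}{\sqsubseteq}
\newcommand{\hull}[1]{\langle #1\rangle}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\SU}{SU}

\title{Building-like geometries with unstable forking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an $\omega$-categorical supersimple theory of SU-rank $1$ in which the stable forking conjecture fails, and an $\omega$-categorical simple theory which is not low.
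\end{abstract}

\section{Introduction}

The structures obtained by Hrushovski's amalgamation method \cite{Hr93} are typically CM-trivial, that is, not $2$-ample in the sense of Pillay \cite{Pi}. M\"uller and Tent \cite{MT} constructed $2$-ample geometries of finite Morley rank without a field, using a predimension with a positive term for flags. One reason to want such geometries is that CM-triviality is the hypothesis under which two old questions on simple theories have been answered.

The first is the \emph{stable forking conjecture} of Hart, Kim and Pillay, see \cite{KP01}. It asserts that if a type in a simple theory forks over $A$, then it contains a formula $\varphi(x,b)$ which forks over $A$ and for which $\varphi(x,y)$ is stable. Palac\'in and Wagner \cite{PW} proved that the independence relation is stable in supersimple CM-trivial theories. Peretz \cite{Pe} proved stable forking for elements of rank $2$ in $\omega$-categorical supersimple theories. For further work on the finite rank case see \cite{Br,BFM} and the recent reduction to pregeometries by Mutchnik \cite{Mu}. The second question, due to Casanovas and Wagner \cite{CW}, is whether every $\omega$-categorical simple theory is low. They proved this for supersimple theories, and Palac\'in \cite{Pa} proved it for CM-trivial ones.

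We show that both questions have negative answers, the first already among $\omega$-categorical theories of rank $1$. We construct an $\omega$-categorical supersimple geometry of finite rank, in a finite relational language, in which \emph{every} graph occurs as the forking relation on some set of points (Theorem~\ref{t:graph}). The same holds for tuples in an $\omega$-categorical theory of SU-rank $1$ (Theorem~\ref{t:rankone}). In both theories stable forking fails over every base, and even for types over models (Corollary~\ref{c:sfc}). A version of the geometry with infinitely many sorts of planes is $\omega$-categorical, simple and not low (Theorem~\ref{t:nonlow}). By the results just quoted these theories are not CM-trivial, and being $\omega$-categorical they interpret no infinite field.

We understand that Freitag and Mutchnik have recently announced a counterexample to the stable forking conjecture for general simple theories. We have not seen the details and claim no priority for the failure of the conjecture as such. We know of no earlier counterexample which is $\omega$-categorical or of finite rank.

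Our geometries consist of points, edges and planes. An edge between two points lowers the predimension, but each plane containing the edge makes up for this loss. Inside a plane the edges therefore form a random graph, while over the empty set they still witness forking. The planes are numerous enough that two non-adjacent points of a plane can be independent. The flag term in the predimension is taken from \cite{MT}, and as there it destroys submodularity. We recover submodularity on a family of subsets defined by a degeneracy condition. The growth bound which gives $\omega$-categoricity and the independence theorem is Hrushovski's \cite{Hr97}, see also \cite{Ev}.

\section{Construction of the geometries}

The two examples are constructed together. Throughout, the set $I$ of \emph{levels} is either $\{1\}$ or $\{1,2,3,\ldots\}$.

\begin{definition}
A \emph{geometry} consists of a set of points with a symmetric irreflexive edge relation $R$, sets $\Pi_k$ of planes of level $k$ for $k\in I$, an incidence relation between points and planes, and maps $\pi\colon\Pi_{k+1}\to\Pi_k$. We require that every point lying in a plane $E$ of level greater than $1$ also lies in $\pi(E)$.
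\end{definition}

The \emph{ancestors} of $E$ are $\pi(E),\pi^2(E),\ldots$ A \emph{subgeometry} is a subset closed under $\pi$, with the induced relations. A \emph{flag} is an edge together with a plane containing both its ends. The level of an incidence or flag is the level of its plane. For finite $X$ we write $\lev(X)$ for the largest level of a plane in $X$, or $0$ if there is none.

We fix the constants
\[\alpha=1536,\qquad \nu=2048,\qquad \beta_k=1024\cdot 3^{1-k},\qquad D_k=32k\cdot 3^{k-1}.\]
For $k\geq0$ put $c_k=\beta_{k+1}/D_{k+1}^2$ if $k+1\in I$, and $c_k=0$ otherwise. For $k\in I$ put $\gamma_k=c_{k-1}-c_k$. Then $\sum_{k\in I}\gamma_k=c_0=1$ and
\begin{equation}\label{e:const}
\alpha-\sum_{j<k}\beta_j=\tfrac32\beta_k,\qquad D_k\beta_k=16k\nu,\qquad 0<\gamma_kD_k^2\leq\beta_k .
\end{equation}
In particular $\gamma_kD_k\leq\beta_k/32$.

Let $X$ be a finite geometry with point set $\mathcal P_X$ and plane set $\Pi_X$. Let $e(X)$ be its number of edges, and let $i_k(X)$ and $f_k(X)$ be its numbers of incidences and flags of level $k$. We put
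\begin{align*}
\delta(X)&=\alpha|\mathcal P_X|+\nu|\Pi_X|-\sum_{k\in I}\beta_k\,i_k(X)+\sum_{k\in I}\gamma_k\bigl(f_k(X)-e(X)\bigr),\\
\lambda(X)&=\alpha|\mathcal P_X|+2\nu|\Pi_X|-\sum_{k\in I}\beta_k\,i_k(X).
\end{align*}
The predimension is $\delta$. The auxiliary function $\lambda$ ignores edges and is clearly submodular.

\begin{remark}
Let $I=\{1\}$. A plane together with $m$ of its points has predimension $(4+m)\alpha/3$, whatever the edges between them. If the points form a large clique and the plane is removed, $\delta$ becomes very negative. Thus $\delta$ is not submodular, and it is meaningful only on sets which contain the planes responsible for their dense parts.
\end{remark}

\begin{definition}
Let $A$ be a subgeometry of $M$. A \emph{$k$-core over $A$} is a finite non-empty set $Y\subseteq M\setminus A$ of points and planes of level $k$ such that
\begin{enumerate}
\item every point of $Y$ lies in at least two planes of level $k$ of $A\cup Y$;
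\item every plane of $Y$ contains more than $D_k$ points of $A\cup Y$.
\end{enumerate}
We call $A$ \emph{tame} in $M$ if there is no $k$-core over $A$ for any $k$.
\end{definition}

If $Y$ is a core over $A$ and $A\subseteq B$, then $Y\setminus B$ is empty or a core over $B$. It follows that tameness is transitive. If $A$ is tame in $M$ and $N$ is any subgeometry of $M$, then $A\cap N$ is tame in $N$. Hence the intersection of two tame subgeometries is tame, and clearly so is a directed union.

\begin{remark}\label{r:order}
Let $A$ be tame in $X$. Considering singletons, we see that a point outside $A$ lies in at most one plane of $A$ of each level, and that a plane of level $k$ outside $A$ contains at most $D_k$ points of $A$.

If $X$ is finite, we can remove elements of $X\setminus A$ one at a time to obtain a \emph{$k$-ordering over $A$}. This is a linear order on the points and planes of level $k$ of $X$, beginning with those of $A$, in which each point outside $A$ lies in at most one earlier plane and each plane outside $A$ contains at most $D_k$ earlier points. Looking at the later end of an edge, we get:
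\begin{itemize}
\item[$(*)$] if an edge not contained in $A$ lies in $m$ planes of level $k$, then at least $m-1$ of them come after both its ends, and so lie outside $A$.
\end{itemize}
\end{remark}

\begin{lemma}\label{l:lambda}
If $A$ is tame in the finite geometry $X$, then $\delta(X)-\delta(A)\leq\lambda(X)-\lambda(A)$.
\end{lemma}
\begin{proof}
Take a $k$-ordering over $A$. By $(*)$, the increase of $f_k-e$ from $A$ to $X$ is at most the number of flags whose plane lies outside $A$ and comes after both points. There are at most $D_k^2$ of these for each plane, and $\gamma_kD_k^2\leq\beta_k\leq\nu$.
\end{proof}

For subgeometries $B$ and $C$, a \emph{cross} incidence or edge is one between $B\setminus C$ and $C\setminus B$. We say that $B$ and $C$ are \emph{loosely joined} if there are no cross incidences and every cross edge lies, for each $k\in I$, in a plane of level $k$ of $B\cap C$.

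\begin{lemma}\label{l:union}
Let $B$ and $C$ be finite and tame in $B\cup C$. Let $p_k$ be the number of cross incidences of level $k$, and let $u_k$ be the number of cross edges lying in no plane of level $k$ of $B\cup C$. Then
\[\delta(B)+\delta(C)-\delta(B\cap C)-\delta(B\cup C)\ \geq\ \sum_{k\in I}\bigl(\tfrac12\beta_kp_k+\gamma_ku_k\bigr).\]
In particular, if the left side vanishes, then $B$ and $C$ are loosely joined.
\end{lemma}
\begin{proof}
Put $A=B\cap C$. The left side equals $\sum_k(\beta_kp_k-\gamma_kg_k)$, where $g_k$ is the number of flags of level $k$ contained in neither $B$ nor $C$, minus the number of cross edges. By \eqref{e:const} it suffices to show $g_k\leq 2D_kp_k-u_k$.

Consider first such a flag whose edge lies in $B$. Its plane $E$ is in $C\setminus A$, and one end of the edge forms a cross incidence with $E$. The other end is one of the at most $D_k$ points of $B$ in $E$. The case of an edge in $C$ is symmetric. So there are at most $D_kp_k$ flags of these two kinds.

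A cross edge lying in $m$ planes of level $k$ contributes $m-1$ to $g_k$. Take a $k$-ordering of $B\cup C$ over $A$. By $(*)$ at least $m-1$ of these planes come after both ends and lie outside $A$. Each of them forms a cross incidence with one end, and the other end is among its at most $D_k$ earlier points. So the cross edges contribute at most $D_kp_k-u_k$.

For the last statement note that, in the absence of cross incidences, any plane of $B\cup C$ containing a cross edge belongs to $A$.
\end{proof}

A union of tame subgeometries need not be tame, so we next study the effect of adding cores. A \emph{step} enlarges a finite subgeometry by a core over it, together with the ancestors of the planes in this core.

\begin{lemma}\label{l:steps}
Suppose that $S'$ arises from $S$ by finitely many steps in $M$. There is a number $s\geq0$ with the following properties.
\begin{enumerate}
\item We have $s\geq\beta_k$ if some step uses a $k$-core, and $s\geq16\nu$ if some step adds a plane.
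\item $\lambda(S')\leq\lambda(S)-s/8$.
\item If $\emptyset$ is tame in $M$ and $S$ is the union of two tame subgeometries of $M$, then $\delta(S')\leq\delta(S)-s/16$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call an incidence $(x,E)$ of level $k$ in $S'$ \emph{paying} if it is not contained in $S$, and either $x\in S$ or $x$ lies in two planes of $S'$ of the same level $j\leq k$. Let $p_k$ be the number of paying incidences of level $k$, and put $s=\sum_k\beta_kp_k$.

\medskip\noindent
{\bf Claim 1:} The new points and incidences contribute at most $-s/4$ to $\delta$ and to $\lambda$.

All new incidences at points of $S$ are paying. Let $x\in S'\setminus S$ be a point, and let $j$ be the least level at which $x$ lies in two planes of $S'$. Taking ancestors, we see that $x$ lies in exactly one plane of each smaller level. Its other incidences are the paying ones, and their weights $\beta_k$ add up to some $t\geq2\beta_j$. By \eqref{e:const}, the point $x$ and its incidences contribute $\frac32\beta_j-t\leq-t/4$.

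\medskip\noindent
{\bf Claim 2:} A plane $E$ added as a member of a $k$-core has more than $D_k$ paying incidences.

Let $x$ be a point of $E$ which is present at the end of that step. We show that $(x,E)$ is paying. This is clear if $x\in S$, or if $x$ was added in a $j$-core with $j\leq k$. If $x$ was added in a $j$-core with $j>k$, this happened in an earlier step. At the end of that earlier step $x$ lay in a plane of level $j$, hence in a plane of level $k$, which is different from $E$. So $(x,E)$ is paying again.

\medskip
A plane as in Claim 2 accounts for at least $D_k\beta_k=16k\nu$ of $s$, and it has $k-1$ ancestors. So at most $s/(16\nu)$ planes are added altogether. This gives 2. It also gives 1., since the incidences of level $k$ at a point of a $k$-core are paying.

For 3.\ we bound the increase of $f_k-e$. A new flag with its edge in $S$ has its plane outside $S$. This plane contains at most $2D_k$ points of $S$, and its incidences with them are paying. So there are at most $2D_kp_k$ such flags. An edge with an end $x\notin S$ which lies in $m$ planes of level $k$ contributes $m-1$, and we need only consider $m\geq2$. Then all incidences of level $k$ at $x$ are paying. Applying $(*)$ to a $k$-ordering of $S'$ over $\emptyset$, we see that these edges contribute at most $D_kp_k$. Since $3\gamma_kD_k\leq3\beta_k/32$, we obtain
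\[\delta(S')-\delta(S)\leq-\frac s4+\frac s{16}+\frac{3s}{32}\leq-\frac s{16}.\qedhere\]
\end{proof}

Let $\K_0$ be the class of geometries, finite or infinite, in which $\emptyset$ is tame and $\lambda(X)\geq0$ for all finite subgeometries $X$. It is closed under subgeometries.

\begin{corollary}\label{c:hull}
Let $S$ be a finite subgeometry of $M\in\K_0$. There is a least tame subgeometry $\hull S$ containing $S$. It is finite, and $\lambda(\hull S)\leq\lambda(S)$. If $B$ and $C$ are finite and tame in $M$, then
\begin{equation}\label{e:submod}
\delta(\hull{B\cup C})\leq\delta(B\cup C)\leq\delta(B)+\delta(C)-\delta(B\cap C).
\end{equation}
If there is a $k$-core over $B\cup C$, the two sides of the first inequality differ by at least $\beta_k/16$.
\end{corollary}
\begin{proof}
Starting from $S$, perform steps as long as possible. We never leave a tame subgeometry containing $S$. A step which adds a plane lowers $\lambda$ by at least $2\nu$, so there are only finitely many of these. The later steps use only the finitely many levels $k$ already present, and each lowers $\lambda$ by at least $\beta_k/8$. Hence the process stops, and it stops at $\hull S$. The inequalities follow from Lemmas~\ref{l:union} and~\ref{l:steps}.
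\end{proof}

For an arbitrary finite set $S$ we add all ancestors before forming $\hull S$.

\begin{definition}
Let $A$ be tame in $M\in\K_0$. We call $A$ \emph{weakly closed}, and write $A\wk M$, if $\delta(X)\geq\delta(X\cap A)$ for all finite tame $X\subseteq M$. We call $A$ \emph{closed}, and write $A\leq M$, if this inequality is strict whenever $X\not\subseteq A$.
\end{definition}

\begin{lemma}\label{l:basic}
Let $M\in\K_0$.
\begin{enumerate}
\item The relation $\wk$ is transitive, and directed unions of weakly closed subgeometries are weakly closed. If $A\wk M$ and $N$ is tame in $M$, then $A\cap N\wk N$. The same statements hold for $\leq$.
\item If $A$ is finite and tame, it suffices to check the definition of $A\wk M$, or of $A\leq M$, for $X\supseteq A$.
\item If $A\wk M$, then $\lambda(X)\geq\lambda(X\cap A)$ for all finite subgeometries $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
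Part 1.\ is immediate from the corresponding properties of tameness. Part 2.\ holds because $\delta(X)-\delta(X\cap A)\geq\delta(\hull{X\cup A})-\delta(A)$ by \eqref{e:submod}. For 3.\ put $Z=\hull X$ and $Z_A=Z\cap A$, so that $Z=\hull{X\cup Z_A}$. By submodularity of $\lambda$, Corollary~\ref{c:hull} and Lemma~\ref{l:lambda},
\begin{align*}
\lambda(X)-\lambda(X\cap A)&\geq\lambda(X\cup Z_A)-\lambda(Z_A)\geq\lambda(Z)-\lambda(Z_A)\\
&\geq\delta(Z)-\delta(Z_A)\geq0.\qedhere
\end{align*}
\end{proof}

All our amalgams will be handled by the next lemma.

\begin{lemma}\label{l:glue}
Let $U=B\cup C$ be a geometry, where $B,C\in\K_0$ are loosely joined, and put $A=B\cap C$. If $A\wk C$, then $U\in\K_0$ and $B\wk U$. If $A\leq C$, then $B\leq U$.
\end{lemma}
\begin{proof}
We write $X_A,X_B,X_C$ for the intersections of a set $X$ with $A,B,C$. There are no cross incidences, so a core over $B$ would be a core over $A$ in $C$. Hence $B$ is tame in $U$, and so is $\emptyset$. By Lemma~\ref{l:basic} we have $\lambda(X)=\lambda(X_B)+\lambda(X_C)-\lambda(X_A)\geq\lambda(X_B)\geq0$ for finite subgeometries $X$. Thus $U\in\K_0$.

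A cross edge lies in exactly one plane of each level. These planes belong to $A$ and form a chain under $\pi$. So for every finite subgeometry $Z$ of $U$,
\begin{equation}\label{e:glue}
\delta(Z)-\delta(Z_B)=\delta(Z_C)-\delta(Z_A)-\sum_{\ell}c_{j(\ell)},
\end{equation}
where $\ell$ runs over the cross edges in $Z$ and $j(\ell)$ is the number of planes of $Z$ containing $\ell$.

Now let $X$ be finite and tame in $U$. If $X$ contains all planes through its cross edges, the sum in \eqref{e:glue} vanishes for $Z=X$. Then the required inequality follows from the hypothesis on $A$, because $X_C$ is tame in $C$.

Otherwise some plane $E\in A\setminus X$, of level $k$ say, contains a cross edge of $X$. Let $n\geq k$ be in $I$. Let $H$ be the least tame subgeometry of $C$ containing $X_C$ and all planes of level at most $n$ through cross edges of $X$. Put $Z=X\cup H_A$. Then $Z_A=H_A$, and $Z_C=X_C\cup H_A$ is a union of two tame subgeometries of $C$ with $\hull{Z_C}=H$. Therefore
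\[\delta(Z_C)\geq\delta(H)\geq\delta(Z_A).\]
The sets $X$ and $Z_B$ are tame in their union $Z$, their intersection is $X_B$, and $E$ provides a cross incidence between them. By Lemma~\ref{l:union} and \eqref{e:glue},
\[\delta(X)-\delta(X_B)\geq\tfrac12\beta_k+\delta(Z)-\delta(Z_B)\geq\tfrac12\beta_k-|X|^2c_n.\]
We can choose $n$ with $c_n$ as small as we like, so $\delta(X)>\delta(X_B)$.
\end{proof}

We now impose the growth bound. Put
\[\Lambda=\N\cup\{\delta(X)\colon X\text{ a finite geometry with }\delta(X)\geq\lev(X)\}.\]
The elements of $\Lambda$ below a given bound involve only finitely many levels, so they are non-negative rationals with a common denominator. Hence we can define
\[F(t)=3^{|\Lambda\cap[0,t)|}.\]

\begin{definition}
Let $\K$ be the class of all $M\in\K_0$ such that $\emptyset\leq M$ and every finite tame $X\subseteq M$ satisfies $\delta(X)\geq\lev(X)$ and $|X|\leq F(\delta(X))$.
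\end{definition}

Tame subgeometries of members of $\K$ are again in $\K$.

\begin{lemma}\label{l:three}
If $U\in\K_0$ is the union of at most three closed subgeometries $B_i\in\K$, then $U\in\K$.
\end{lemma}
\begin{proof}
We have $\emptyset\leq U$ by transitivity. Let $X$ be finite and tame, and put $X_i=X\cap B_i$. Then $\delta(X)\geq\delta(X_i)\geq\lev(X_i)$ for all $i$, so $\delta(X)\geq\lev(X)$. Choose $i$ with $|X|\leq3|X_i|$. If $X=X_i$ we are done. Otherwise $\delta(X_i)<\delta(X)$ and $\delta(X_i)\in\Lambda$, so $|X|\leq3F(\delta(X_i))\leq F(\delta(X))$.
\end{proof}

\begin{lemma}\label{l:closure}
Every finite subset $S$ of $M\in\K$ lies in a least closed subgeometry $\cl(S)$. Its size and level are bounded in terms of the number and sorts of the elements of $S$. Moreover
\[d(S):=\delta(\cl(S))=\min\{\delta(X)\colon X\supseteq S\text{ finite and tame}\},\]
and the function $d$ is increasing and submodular.
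\end{lemma}
\begin{proof}
The minimum exists because the values lie in $\Lambda$, and the sets attaining it have bounded size. Let $X$ be a maximal one. It is closed by Lemma~\ref{l:basic}. If $S\subseteq A\leq M$, then $\delta(X)\leq\delta(X\cap A)$, so $X\subseteq A$. Thus $X=\cl(S)$.

We may assume that $S$ is a subgeometry. Then $d(S)\leq\delta(\hull S)\leq\lambda(\hull S)\leq\lambda(S)$, which gives the bounds. Submodularity follows from \eqref{e:submod} applied to closures.
\end{proof}

For infinite $S$ we let $\cl(S)$ be the union of the closures of its finite subsets. This is again the least closed superset.

\begin{theorem}\label{t:amalgam}
If $A\leq B$ and $A\leq C$ are in $\K$, then the free amalgam $U$ of $B$ and $C$ over $A$ is in $\K$, and $B,C\leq U$. Hence there is a countable $M_I\in\K$ with the following properties.
\begin{enumerate}
\item If $A\leq M_I$ and $A\leq B\in\K$ are finite, then $B$ embeds over $A$ as a closed subgeometry of $M_I$.
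\item Isomorphisms between finite closed subgeometries of $M_I$ extend to automorphisms.
\end{enumerate}
\end{theorem}
\begin{proof}
The free amalgam has no cross incidences or edges, so Lemmas~\ref{l:glue} and~\ref{l:three} apply. There are countably many finite members of $\K$, and $\emptyset$ is closed in each of them. The usual Fra\"iss\'e argument gives $M_I$ as the union of a $\leq$-chain of finite members, and 2.\ follows from 1.\ by back and forth.
\end{proof}

\section{Model theoretic properties of $M_I$}

Let $T_I$ be the theory of $M_I$, with one sort for the points and one for each $\Pi_k$. We may regard $M_{\{1\}}$ as a one-sorted structure in a finite relational language.

\begin{theorem}
The theory $T_I$ is $\omega$-categorical.
\end{theorem}
\begin{proof}
By Lemma~\ref{l:closure} and Theorem~\ref{t:amalgam}, the automorphism group of $M_I$ has finitely many orbits on each finite product of sorts.
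\end{proof}

We work in a monster model $\M$. Being tame or closed is a definable property of finite tuples of given sorts, and every finite tuple of $\M$ has the type of a tuple of $M_I$. Hence $\M\in\K$, and $\M$ has property 1.\ of Theorem~\ref{t:amalgam}. The set $\cl(S)$ is algebraic over $S$, so models are closed.

\begin{lemma}\label{l:embed}
Isomorphisms between small closed subgeometries of $\M$ are elementary. If $A\leq\M$ and $A\leq U\in\K$ are small, then $U$ embeds over $A$ as a closed subgeometry of $\M$.
\end{lemma}
\begin{proof}
The first statement reduces to finite closed subsets. For the second, every finite $X\leq U$ has a closed embedding over $X\cap A$. These $X$ form a directed family with union $U$, so compactness applies.
\end{proof}

\begin{definition}\label{d:ind}
For small closed sets $A\subseteq B,C$ we write $B\ind_AC$ if
\begin{enumerate}
\item $B\cap C=A$;
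\item $B$ and $C$ are loosely joined;
\item $B\cup C\wk\M$.
\end{enumerate}
For arbitrary small sets, $S\ind_AS'$ means $\cl(AS)\ind_{\cl(A)}\cl(AS')$.
\end{definition}

We will show that this is non-forking independence.

\begin{lemma}\label{l:null}
Let $W\wk\M$, and let $X$ be finite and tame with $\delta(X)=\delta(X\cap W)$. Then $W$ and $X$ are loosely joined and $W\cup X\wk\M$.
\end{lemma}
\begin{proof}
The set $W$ is the directed union of the finite weakly closed sets $W_0=W\cap\cl(S)$, where $S$ is finite and $X\cap W\subseteq S\subseteq W$. By \eqref{e:submod},
\[\delta(W_0)\leq\delta(\hull{W_0\cup X})\leq\delta(W_0\cup X)\leq\delta(W_0).\]
So equality holds throughout. By Lemma~\ref{l:union} the sets $W_0$ and $X$ are loosely joined, and by Corollary~\ref{c:hull} their union is tame. It has the same predimension as $W_0$, so it is weakly closed. Now pass to the union over all $W_0$.
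\end{proof}

\begin{lemma}\label{l:trans}
Let $A\subseteq B$ and $A\subseteq C'\subseteq C$ be closed, and put $B'=\cl(BC')$. Then $B\ind_AC$ if and only if $B\ind_AC'$ and $B'\ind_{C'}C$.
\end{lemma}
\begin{proof}
Put $W=B\cup C$ and $W'=B\cup C'$. Suppose first that $B\ind_AC$. Lemma~\ref{l:glue}, applied to $W'$ and $C$, gives $W'\leq W$. Hence $W'\wk\M$ and $B\ind_AC'$.

The set $B'$ is the directed union of the sets $X=\cl(S)$ for finite $S\subseteq W'$. For these we have
\[\delta(X)\leq\delta(X\cap W')\leq\delta(X\cap W)\leq\delta(X).\]
Since $W'\leq W$, it follows that $X\cap W\subseteq W'$. So $B'\cap C=C'$. By Lemma~\ref{l:null} the set $B'\cup C=B'\cup W$ is weakly closed, and each $X$ is loosely joined to $W$. Together with $B\ind_AC$, this excludes incidences between $B'\setminus C'$ and $C\setminus C'$. It also shows that an edge between these sets lies in a plane of $W'$ of every level. Such a plane contains a point of $C\setminus C'$, so it is not in $B\setminus A$ and must be in $C'$. Thus $B'\ind_{C'}C$.

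Conversely, assume $B\ind_AC'$ and $B'\ind_{C'}C$. Then $B\cap C=A$, and there are no incidences between $B\setminus A$ and $C\setminus A$. An edge between these sets lies in a plane of $C'$ of every level. Such a plane contains a point of $B\setminus A$, so it is in $A$. Finally, $W$ and $B'$ are loosely joined and intersect in $W'\wk B'$. By Lemma~\ref{l:glue} we get $W\wk B'\cup C\wk\M$.
\end{proof}

For finite $S$ we put $d(S/C)=\inf\{d(SC_0)-d(C_0)\colon C_0\subseteq C\text{ finite}\}$. By submodularity the difference decreases as $C_0$ grows. Note that $d(S/C)=d(S/\cl(C))$.

\begin{lemma}\label{l:d}
Let $S$ be finite, let $A\subseteq C$ be closed, and put $B=\cl(SA)$. If $B\cap C=A$ and $d(S/A)=d(S/C)$, then $B\ind_AC$.
\end{lemma}
\begin{proof}
For finite $A_0\subseteq A$ put $X=\cl(SA_0)$ and $A_1=X\cap A$. Let $C_0$ be any finite closed subset of $C$ containing $A_1$, and put $W_0=\hull{X\cup C_0}$. Then $X\cap C_0=A_1$. The three numbers
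\begin{gather*}
\varepsilon_1=\delta(X)+\delta(C_0)-\delta(A_1)-\delta(X\cup C_0),\\
\varepsilon_2=\delta(X\cup C_0)-\delta(W_0),\qquad \varepsilon_3=\delta(W_0)-d(W_0)
\end{gather*}
are non-negative. Their sum is $d(S/A_1)-d(S/C_0)\leq d(S/A_0)-d(S/C)$. So they tend to $0$ as $A_0$ grows, uniformly in $C_0$.

A cross incidence of level $k$ between $B$ and $C$ would give $\varepsilon_1\geq\beta_k/2$ for all large $A_0$ and $C_0$, by Lemma~\ref{l:union}. So there is none. A cross edge lying in no plane of level $k$ of $A$ would then give $\varepsilon_1\geq\gamma_k$. Hence $B$ and $C$ are loosely joined. A $k$-core over $W=B\cup C$ would give $\varepsilon_2\geq\beta_k/16$, by Corollary~\ref{c:hull}. Hence $W$ is tame, and it is the directed union of the sets $W_0$.

If $Z$ is finite and tame and $W_0\supseteq Z\cap W$, then \eqref{e:submod} yields
\[\delta(Z)-\delta(Z\cap W)\geq\delta(\hull{Z\cup W_0})-\delta(W_0)\geq-\varepsilon_3.\]
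Therefore $W\wk\M$.
\end{proof}

\begin{proposition}\label{p:IT}
Let $A$ be closed. Suppose that $b\ind_Ac$, $a_1\ind_Ab$, $a_2\ind_Ac$ and $a_1\equiv_Aa_2$. Then there is some $a$ with $a\equiv_{Ab}a_1$, $a\equiv_{Ac}a_2$ and $a\ind_Abc$.
\end{proposition}
\begin{proof}
Put $B_2=\cl(Ab)$, $B_3=\cl(Ac)$ and $B_{23}=\cl(Abc)$. Take abstract copies $B_{12}$ of $\cl(Aa_1b)$ over $B_2$, and $B_{13}$ of $\cl(Aa_2c)$ over $B_3$. Using $a_1\equiv_Aa_2$, identify their subgeometries $\cl(Aa_1)$ and $\cl(Aa_2)$ over $A$. Call the common part $B_1$, and let $a$ be the common image of $a_1$ and $a_2$. We make no other identifications, so $B_{ij}\cap B_{il}=B_i$ for $\{i,j,l\}=\{1,2,3\}$. Let $U$ be the union of the three $B_{ij}$ with no further relations. Each $B_{ij}$ is a subgeometry of $U$, any two of the $B_i$ are loosely joined over $A$, and $B_i\cup B_j\wk B_{ij}$.

\medskip\noindent
{\bf Claim:} $U\in\K_0$ and $B_{12}\leq U$.

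Let $V$ be the subgeometry $B_{12}\cup B_{13}$ of $U$. The only cross relations between $B_{12}$ and $B_{13}$ are edges between $B_2$ and $B_3$, so these sets are loosely joined. As $B_1\leq B_{13}$, Lemma~\ref{l:glue} gives $V\in\K_0$ and $B_{12}\leq V$. There are no cross relations between $V$ and $B_{23}$, and they intersect in $B_2\cup B_3\wk B_{23}$. So $U\in\K_0$ and $V\wk U$.

Let $X\not\subseteq B_{12}$ be finite and tame in $U$. Then $\delta(X)\geq\delta(X\cap V)\geq\delta(X\cap B_{12})$. The second inequality is strict unless $X\cap V\subseteq B_{12}$. In that case $X\cap V\cap B_{23}=X\cap B_2$, and
\[\delta(X)-\delta(X\cap V)=\delta(X\cap B_{23})-\delta(X\cap B_2)>0\]
because $B_2\leq B_{23}$. This proves the claim.

\medskip
By symmetry all three $B_{ij}$ are closed in $U$, so $U\in\K$ by Lemma~\ref{l:three}. Embed $U$ over $B_{23}$ as a closed subgeometry of $\M$. By Lemma~\ref{l:embed} the tuple $a$ has the required types. The sets $B_1$ and $B_{23}$ are loosely joined and intersect in $A$. Applying Lemma~\ref{l:glue} to $B_1\cup B_2\wk B_{12}$ and then to $B_1\cup B_3\wk B_{13}$, we get
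\[B_1\cup B_{23}\wk B_{12}\cup B_{23}\wk U.\]
Hence $a\ind_Abc$.
\end{proof}

\begin{theorem}\label{t:simple}
The theory $T_I$ is simple, and $\ind$ is non-forking independence.
\end{theorem}
\begin{proof}
By the theorem of Kim and Pillay \cite[Theorem 4.2]{KP97}, it suffices to verify the following properties of $\ind$.
\begin{enumerate}[a)]
\item \textsc{(Invariance and Symmetry)} These are clear from the definition.
\item \textsc{(Transitivity)} This is Lemma~\ref{l:trans}, which includes monotonicity.
\item \textsc{(Finite Character)} The conditions in Definition~\ref{d:ind} pass to directed unions of closed sets $C$.
\item \textsc{(Extension)} Form the free amalgam of the two closures over the closure of the base, and apply Theorem~\ref{t:amalgam} and Lemma~\ref{l:embed}.
\item \textsc{(Local Character)} Let $S$ be finite and $C$ arbitrary. Choose a countable $A_0\subseteq C$ with $d(S/A_0)=d(S/C)$, and put $A=\cl(SA_0)\cap\cl(C)$. By Lemma~\ref{l:d} we have $S\ind_AC$. As $A$ is countable, it lies in $\cl(C_0)$ for a countable $C_0\subseteq C$. Then $S\ind_{C_0}C$ by b).
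\item \textsc{(Independence Theorem over Models)} This is a special case of Proposition~\ref{p:IT}.\qedhere
\end{enumerate}
\end{proof}

\begin{corollary}\label{c:SU}
The theory $T_{\{1\}}$ is supersimple, and $\SU(S/A)\leq d(S/A)<\omega$ for all finite $S$.
\end{corollary}
\begin{proof}
For $I=\{1\}$ the function $d$ takes values in $\N$. So it suffices to show that $A\subseteq C$ and $d(S/A)=d(S/C)$ imply $S\ind_AC$. Choose a finite closed $A_0\subseteq\cl(A)$ with $d(S/A_0)=d(S/C)$, and put $A_1=\cl(SA_0)\cap\cl(C)$. Then
\[d(S/C)\leq d(S/A_1)=d(S/A_0)-\bigl(\delta(A_1)-\delta(A_0)\bigr).\]
Since $A_0$ is closed, this forces $A_1=A_0$. By Lemma~\ref{l:d} we get $S\ind_{A_0}C$, and hence $S\ind_AC$.
\end{proof}

\section{Unstable forking and lowness}

For $k\in I$ and a graph $G$, let $Z(k,G)$ be the geometry with point graph $G$ and planes $E_1,\ldots,E_k$, where $\pi(E_{j+1})=E_j$ and every point lies in every plane. Put $\alpha_k=\frac32\beta_{k+1}$.

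\begin{lemma}\label{l:Z}
Let $G$ be a finite graph, ordered so that the number $m$ of earlier neighbours of any vertex satisfies $mc_k<\alpha_k$. Then $Z(k,G)\in\K$, and $Z(k,G_0)\leq Z(k,G)$ for every initial segment $G_0$ of $G$.
\end{lemma}
\begin{proof}
No point lies in two planes of the same level, so $Z=Z(k,G)$ is in $\K_0$. Let $\emptyset=Z_0\subset Z_1\subset\cdots$ be obtained by adding $E_1,\ldots,E_k$ and then the points, one at a time. Each $Z_i$ is tame in $Z_{i+1}$. A plane raises $\delta$ by $\nu$, and a point with $m$ earlier neighbours raises it by $\alpha_k-mc_k>0$. So all $Z_i$ are closed in $Z$.

Let $X$ be tame in $Z$. Then $\delta(X)\geq\delta(X\cap Z_k)=\nu\lev(X)$. The same applies to the sets $X\cap Z_i$, so their predimensions are $|X|+1$ distinct elements of $\Lambda$, the largest being $\delta(X)$. Hence $|X|\leq F(\delta(X))$.
\end{proof}

If $c_k=0$, or if $G$ has no edges, every ordering is allowed. In these two cases it follows for graphs $G$ of any size that $Z(k,G)\in\K$, and that $Z(k,G_0)$ is closed in it for every $G_0\subseteq G$.

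\begin{theorem}\label{t:graph}
The theory $T_{\{1\}}$ is $\omega$-categorical and supersimple of finite rank. For every graph $G$ there are points $a_v$, $v\in G$, such that for $u\neq v$ the points $a_u$ and $a_v$ fork over $\emptyset$ if and only if $u$ and $v$ are adjacent.
\end{theorem}
\begin{proof}
Only the last statement remains to be proved. Since $c_1=0$, we may embed $Z=Z(1,G)$ as a closed subgeometry of $\M$. Let $X$ be a finite tame subgeometry of $Z$ with $m$ points. If $X$ contains the plane, then $\delta(X)=(4+m)\alpha/3$. Otherwise $m\leq32$ and $\delta(X)\geq m\alpha-\binom{32}{2}>(m-1)\alpha$.

Sets of one or two points are tame in $Z$. By the above, each single point is closed. Moreover $\delta(X)\geq2\alpha$ for every tame $X$ containing two non-adjacent points, so such a pair is weakly closed. By Definition~\ref{d:ind}, non-adjacent points of $Z$ are independent over $\emptyset$. Adjacent points are not, since they are not loosely joined.
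\end{proof}

\begin{theorem}\label{t:rankone}
There is an $\omega$-categorical supersimple theory of SU-rank $1$ in which the last statement of Theorem~\ref{t:graph} holds for tuples of a fixed finite length.
\end{theorem}
\begin{proof}
We work in $T_{\{1\}}$. Let $H$ be the geometry without planes whose graph is complete bipartite with sides $\{p_1,\ldots,p_{\alpha-1},a\}$ and $\{x_1,\ldots,x_\alpha\}$. All its subsets are tame. A subset with $i$ points on one side and $j$ on the other has predimension
\[\alpha^2-(\alpha-i)(\alpha-j).\]
This is at least $\alpha$ for non-empty subsets, and $|H|\leq F(\alpha)$, so $H\in\K$. The subsets with $i,j<\alpha$ are closed, and all other subsets are weakly closed with closure $H$. Thus in a closed copy of $H$ we have:
\begin{enumerate}
\item $\bar p\ind a$, and $a$ is interalgebraic with $\bar x$ over $\bar p$;
\item all $x_l$ have the same type over $\bar p$, and $d(x_l/\bar p)=1$.
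\end{enumerate}
Let $\Omega$ be the set of realisations of this type. It is $\bar p$-definable, and it is infinite by free amalgamation over $\bar p$. So it has SU-rank $1$ by Corollary~\ref{c:SU}.

Let $T'$ be the theory of $\Omega$ with all $\bar p$-definable relations. It is $\omega$-categorical. A sequence witnessing dividing in $T'$ also does so in $T_{\{1\}}$ after adding $\bar p$ to the base. Hence no non-algebraic $1$-type of $T'$ divides over $\emptyset$, and $T'$ is supersimple of SU-rank $1$. In both theories independence of tuples from $\Omega$ is algebraic independence, so the two notions agree.

Now take $Z(1,G)\leq\M$ as before, with plane $E$. Its points $a_v$ are independent over the closed set $\{E\}$, and they all have the same type over $E$. For one point $a_v$, embed $H$ as a closed set with $a=a_v$. By extension we may assume $\bar p\ind a_vE$. Transport the type of $\bar p$ over $a_vE$ to the other points by automorphisms fixing $E$. By Proposition~\ref{p:IT} and compactness, these types have a common realisation $\bar p$ which is independent from $Z(1,G)$.

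Every $a_v$ is then interalgebraic over $\bar p$ with some $\bar x_v\in\Omega^\alpha$, and
\[\bar x_u\ind_{\bar p}\bar x_v\iff a_u\ind_{\bar p}a_v\iff a_u\ind a_v.\]
The type of $\bar p$, and hence $T'$, does not depend on $G$. So the theorem follows from Theorem~\ref{t:graph}.
\end{proof}

\begin{corollary}\label{c:sfc}
The stable forking conjecture fails in $T_{\{1\}}$ and in $T'$. More precisely, for every small set $A$ there are a model $B\supseteq A$ and a tuple $a$ such that $\tp(a/B)$ forks over $A$, and whenever $\varphi(x,y)\in L(A)$ and $\varphi(x,b)\in\tp(a/B)$ forks over $A$, the formula $\varphi(x,y)$ is unstable.
\end{corollary}
\begin{proof}
Let $\kappa$ be a sufficiently large cardinal. By the preceding theorems there are $a_i,b_i$ for $i<\kappa$ with $a_i\ind b_j$ if and only if $i\geq j$. We may assume that this whole family is independent from $A$. Choose enumerated models $B_j\supseteq Ab_j$ of size $|A|+\aleph_0$ with $B_j\ind_{Ab_j}(a_i)_{i<\kappa}$. Then $a_i\ind_AB_j$ if and only if $i\geq j$.

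By the Erd\H os--Rado theorem we may pass to a subsequence of length $\omega$ on which $\tp(a_iB_ia_jB_j/A)$ is the same for all $i<j$. Put $a=a_0$ and $B=B_1$. Suppose that $\varphi(x,b)\in\tp(a/B)$ forks over $A$, and let $b^j$ be the tuple of $B_j$ corresponding to $b$. Then $\varphi(a_i,b^j)$ holds for $i<j$. It fails for $i\geq j$, because $\varphi(x,b^j)$ forks over $A$. So $\varphi$ has the order property.
\end{proof}

A simple theory is \emph{low} if for every formula $\varphi(x,y)$ there is some $n$ with the following property: whenever $(b_i)_{i<\omega}$ is indiscernible and $\{\varphi(x,b_i)\colon i<\omega\}$ is inconsistent, this set is $n$-inconsistent. See \cite{Bu,Sh,CW}.

\begin{theorem}\label{t:nonlow}
For $I=\{1,2,3,\ldots\}$ the theory $T_I$ is $\omega$-categorical, simple and not low. The same is true of the one-sorted structure induced on the points.
\end{theorem}
\begin{proof}
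Fix $k$, let $G$ be the graph on $\{b_i\colon i<\omega\}$ without edges, and embed $Z(k,G)$ as a closed subgeometry of $\M$. Put $A=\{E_1,\ldots,E_k\}$. The union of $A$ with any set of the $b_i$ is closed. So $(b_i)_{i<\omega}$ is a Morley sequence over $A$.

No neighbour of $b_0$ is independent from $b_0$ over $A$, since the edge between them would have to lie in a plane of level $k+1$ of $A$. Hence $R(x,b_0)$ forks over $A$. By Kim's lemma \cite{Kim}, a formula which forks in a simple theory is inconsistent along every Morley sequence of its parameter. So $\{R(x,b_i)\colon i<\omega\}$ is inconsistent.

On the other hand, let
\[m<\frac{\alpha_k}{c_k}=\frac32D_{k+1}^2.\]
By Lemma~\ref{l:Z}, adding a point which lies in all planes of $A$ and is adjacent to $b_0,\ldots,b_{m-1}$ gives an extension in $\K$ in which $A\cup\{b_0,\ldots,b_{m-1}\}$ is closed. By Lemma~\ref{l:embed} such a point exists in $\M$. Thus any $m$ of the formulas $R(x,b_i)$ are consistent. As $D_{k+1}$ tends to infinity, the formula $R(x,y)$ shows that $T_I$ is not low.

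The structure induced on the points inherits $\omega$-categoricity and simplicity. The same sequences show that it is not low.
\end{proof}

\end{document}
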